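\documentclass[12pt,a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title{Graded simple Lie algebras with uniformly bounded root spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the graded simple complex Lie algebras, graded by an arbitrary countable abelian group, whose homogeneous components have uniformly bounded dimension and whose neutral component acts diagonalizably with infinitely many weights. Each of them is an algebra of generalized Cartan type $W$ or $S$, or a loop algebra of one. Nothing is assumed about the rank of the grading, its support, finite generation, or the presence of a Virasoro subalgebra. In particular, we determine the simple Lie algebras of countable dimension that have a root space decomposition with uniformly bounded multiplicities.
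\end{abstract}

\vskip 5pt
\noindent{\em 2020 Math. Subj. Class.:} 17B65, 17B66, 17B68, 17B70

\section{Introduction}

Weight modules with finite-dimensional weight spaces over the Witt algebra $W_n$ of vector fields on a torus are well understood. Mazorchuk and Zhao \cite{MZ} found the supports of the simple ones, and Billig and Futorny \cite{BF} then classified them. Part of \cite{MZ} is written for an abstract $\Z^n$-graded Lie algebra whose grading is a root space decomposition with respect to an abelian subalgebra $\g_0$. This raises the question of which algebras such a theory is about. A natural finiteness condition is the one that singles out the tensor modules in \cite{BF}: the adjoint module should be uniformly bounded.

For $\Z$-gradings the question was settled by Mathieu \cite{M1,M2}, following Kac \cite{Kac}. The closest earlier result in higher rank is due to Iohara and Mathieu \cite{IM}, who classified the graded simple $\Z^n$-graded Lie algebras all of whose components have dimension exactly one. The lack of a general classification for $n\geq2$ is pointed out in \cite{AM}. For superalgebras of rank one that contain the Virasoro algebra, see \cite{Bi,CLY}.

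Our main result, Theorem~\ref{main}, allows any bound on the multiplicities, any support, and any countable grading group. It says that if $\g_0$ acts diagonalizably with infinitely many weights, then $\g$ belongs to one of two explicit families of algebras of vector fields. Preliminaries are collected in Section~\ref{s2}, and the theorem is stated and proved in Section~\ref{s3}. Section~\ref{s4} applies it to root space decompositions and to the algebras of \cite{MZ}.

The proof studies the associated variety of the annihilator of the adjoint module. The main step is to show that this variety is not zero. For this we find an $\mathfrak{sl}_2$-subalgebra and read the Jacobi identity as a relation in a module over the Racah algebra. A Capelli identity then shows that the grading torus acts coisotropically on the variety. This yields a subalgebra of finite codimension, so that Cartan's classification applies. The strategy of reaching Cartan's list through a linear form of finite rank comes from \cite{M2}. For finite-dimensional algebras, the link between bounded multiplicities, polynomial identities and coisotropic actions appears in \cite{PS,Pe}. Our analysis of the support is modelled on the roots of Demazure \cite{De}.

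We do not treat the case of finitely many weights, which includes the Lie tori and the algebras with $\g_0=0$. Nor do we treat the case in which the Cartan subalgebras of $\g_0$ do not act diagonalizably.

\section{Notation and preliminaries}\label{s2}

\subsection{Graded Lie algebras}\label{s2.1}

We work over $\C$. We often use the following form of the Nullstellensatz: a nonzero commutative algebra of countable dimension has a homomorphism onto $\C$.

Let $\Lambda$ be a countable abelian group and $\g=\bigoplus_{\alpha\in\Lambda}\g_\alpha$ a graded Lie algebra. An element $\alpha$ with $\g_\alpha\neq0$ is a {\em root}, and we always assume that the roots generate $\Lambda$. We call $\g$
\begin{itemize}
\item {\em graded simple} if it is not abelian and has no graded ideals except $0$ and $\g$;
\item {\em uniformly bounded} if $\dim\g_\alpha\leq N$ for some $N$ and all $\alpha$;
\item {\em balanced} if the roots generate $\Lambda$ as a monoid;
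\item {\em split} if there is a homomorphism $\Lambda\to\g_0^*$ such that $[h,z]=\alpha(h)z$ for all $h\in\g_0$ and $z\in\g_\alpha$.
\end{itemize}
In the split case the images of the roots in $\g_0^*$ are the {\em weights} of $\g$. If $\g$ is uniformly bounded and a Cartan subalgebra $\h$ of $\g_0$ acts diagonalizably on $\g$, then refining the grading by $\h$-weights makes it split. This preserves graded simplicity and uniform boundedness.

Let $M^\times$ be the group of units of the monoid generated by the roots. The $\g_\alpha$ with $\alpha\notin M^\times$ span a graded ideal, so the subalgebra $\bigoplus_{\alpha\in M^\times}\g_\alpha$ is also a quotient of $\g$. Hence a graded simple algebra with $\g_0\neq0$ is balanced.

Let $\g$ be split and graded simple, let $0\neq c\in\g_0$, and put $X=\bigoplus_{\alpha(c)\neq0}\g_\alpha$. Then $X+[X,X]$ is a nonzero graded ideal, so
\begin{equation}\label{gen}
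\g=X+[X,X].
\end{equation}

Let $U_j(\g)$ be the standard filtration of $U(\g)$. We write $I(\g)$ for the annihilator of the adjoint module and $J(\g)=\operatorname{gr}I(\g)\subset S(\g)$. The ideal $J(\g)$ is stable under $\ad\g$. So are its radical and its minimal primes, as the characteristic is zero.

\subsection{The algebras of types $W$ and $S$}\label{s2.2}

Let $\dd\neq0$ be a finite-dimensional subspace of $\Hom(\Lambda,\C)$. An element of $\Lambda$ and its image in $\dd^*$ are denoted by the same letter, and the pairing of $u\in\dd$ with $\beta\in\dd^*$ is written $u(\beta)$ or $\beta(u)$. The space $\C[\Lambda]\otimes\dd$ is a graded Lie algebra with bracket
\begin{equation}\label{br}
[t^\alpha u,t^\beta v]=t^{\alpha+\beta}\bigl(u(\beta)v-v(\alpha)u\bigr).
\end{equation}
It acts on the group algebra $\C[\Lambda]$ by $(t^\alpha u)(t^\beta)=u(\beta)t^{\alpha+\beta}$.

Let $L=\{\ell_1,\dots,\ell_k\}\subset\dd$, $k\geq0$, be such that $(\ell_1,\dots,\ell_k)$ maps $\Lambda$ onto $\Z^k$. Put $\Lambda_+=\{\alpha:\ell_i(\alpha)\geq0\text{ for all }i\}$, and let $W(\Lambda,\dd,L)$ be the subalgebra preserving $\C[\Lambda_+]$. It is spanned by the spaces $t^\alpha\dd$, $\alpha\in\Lambda_+$, and the elements
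\begin{equation}\label{dem}
t^\alpha\ell_i\quad\text{with }\ell_i(\alpha)=-1\text{ and }\ell_j(\alpha)\geq0\text{ for }j\neq i.
\end{equation}
Suppose that $\dim\dd\geq2$ and that $0\neq\chi\in\dd^*$ satisfies $\ell_i(\chi)=1$ for all $i$. The elements $t^\alpha u\in W(\Lambda,\dd,L)$ with $u(\alpha+\chi)=0$ span a subalgebra $\widetilde S$. We denote its second derived algebra by $S(\Lambda,\dd,L,\chi)$.

When $\Lambda\to\dd^*$ is injective, these are algebras of generalized Cartan type. They and their simplicity are studied in \cite{Ka,DZ1,DZ2,Z}; we shall not use those results. In general they are the pull-backs, or loop algebras, of such algebras along the map from $\Lambda$ to its image in $\dd^*$. For $\Lambda=\Z^n$ and $L=\varnothing$, type $W$ includes $W_n$ and the higher rank Virasoro algebras.

\subsection{Formal vector fields}\label{s2.3}

Let $\mathcal W_m=\operatorname{Der}\C[[\tau_1,\dots,\tau_m]]$. Let $\mathcal S_m$ ($m\geq2$), $\mathcal H_m$ ($m\geq4$) and $\mathcal K_m$ ($m\geq3$) be the subalgebras preserving a volume form, a symplectic form and a contact distribution, respectively. A {\em Cartan algebra} is any one of these four. We use the following classical facts.
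\begin{enumerate}[(C1)]
\item If $\mathfrak m$ is a subalgebra of codimension $m$ in a Lie algebra $\kk$, there is a homomorphism $\rho:\kk\to\mathcal W_m$ such that $\mathfrak m$ is the preimage of the fields vanishing at the origin \cite{GS,Bl}.
\item If moreover $\mathfrak m$ is maximal, $\kk$ is perfect and $\dim\rho(\kk)=\infty$, then the closure of $\rho(\kk)$ is a Cartan algebra. This is Cartan's theorem on primitive algebras \cite{Gu}; perfectness excludes the two conformal series.
\item Every continuous derivation of a Cartan algebra is the bracket with a unique element of $\mathcal W_m$. This element preserves the defining form up to a constant factor, or preserves the contact distribution \cite{Mo}.
\item Let $\LL$ be a Cartan algebra and $p$ a covector at the origin lying in a suitable dense Zariski open set. Then the lift of $\LL$ to the cotangent bundle is transitive at $(0,p)$. For each $j\geq1$, $\LL$ contains a field $p(\tau)^jv+(\text{higher terms})$ with $v\neq0$ a constant vector.
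\end{enumerate}
The first part of (C4) holds because the linear isotropy algebra has an open orbit on covectors. For the second, take any $v$ with $p(v)=0$ for $\mathcal S_m$, and the generating function $p(\tau)^{j+1}$ for $\mathcal H_m$ and $\mathcal K_m$.

\subsection{The Racah algebra}\label{s2.4}

Let $\s=\mathfrak{sl}_2$, with $[x,y]=c$, $[c,x]=2x$ and $[c,y]=-2y$. Let $\Omega=\frac14c^2+\frac12(xy+yx)$, and let $R$ be the algebra of $\s$-invariants in $U(\s)^{\otimes3}$. It contains the copies $\Omega_1,\Omega_2,\Omega_3$ of $\Omega$ in the three factors and the diagonal copy $\Omega_4$. These generate a central subalgebra $Z$. It also contains the copies $A$, $B$, $C$ of $\Omega$ placed diagonally in the pairs of factors $12$, $23$, $13$. With $\delta=\Omega_1+\dots+\Omega_4$ we have $A+B+C=\delta$ and (see \cite[Section 3]{GVZ}, where $-A/2$ and $-B/2$ are used)
\begin{align}
[A,[A,B]]&=2\bigl(A^2+AB+BA-\delta A+(\Omega_1-\Omega_2)(\Omega_4-\Omega_3)\bigr),\label{R1}\\
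[B,[B,A]]&=2\bigl(B^2+AB+BA-\delta B+(\Omega_1-\Omega_4)(\Omega_2-\Omega_3)\bigr).\label{R2}
\end{align}
The $SO_3$-invariants of three vectors are generated by the six scalar products and the determinant, whose square is a polynomial in the scalar products. The symbols of $A$, $B$ and the $\Omega_i$ span the scalar products, and the symbol of $[A,B]$ is a nonzero multiple of the determinant. Therefore
\begin{equation}\label{R3}
R=Z[A]\,Z[B]+Z[A]\,[A,B]\,Z[B].
\end{equation}
Permuting the three factors gives similar statements for any two of $A,B,C$.

\section{Classification of uniformly bounded algebras}\label{s3}

\subsection{Formulation of the main result}

\begin{theorem}\label{main}
Let $\Lambda$ be a countable abelian group. Let $\g$ be a split, uniformly bounded, graded simple $\Lambda$-graded Lie algebra with infinitely many weights. Then $\g$ is isomorphic, as a graded Lie algebra, to some $W(\Lambda,\dd,L)$ or $S(\Lambda,\dd,L,\chi)$.
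\end{theorem}

For $\Lambda=\Z^n$ and one-dimensional components, the list reduces to type $W$ with $\dim\dd=1$ and type $S$ with $\dim\dd=2$. These are the non-integrable algebras of \cite{IM}.

In the rest of this section $\g$ is as in Theorem~\ref{main} and $\dim\g_\alpha\leq N$ for all $\alpha$.

\subsection{Auxiliary lemmata on $\mathfrak{sl}_2$}

\begin{lemma}\label{triple}
There are $\alpha\in\Lambda$, $x\in\g_\alpha$ and $y\in\g_{-\alpha}$ such that $c=[x,y]$ satisfies $\alpha(c)=2$ and has infinitely many eigenvalues on $\g$.
\end{lemma}

\begin{proof}
Put $\h_a=[\g_a,\g_{-a}]$. The elements of $\g_0$ with finitely many eigenvalues form a proper subspace $\f$. Assume that the lemma is false. If $a(\h_a)\neq0$, then the pairs with $a([x,y])\neq0$ are Zariski dense in $\g_a\times\g_{-a}$. Thus
\begin{equation}\label{iso}
a(\h_a)\neq0\quad\Longrightarrow\quad\h_a\subset\f.
\end{equation}
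We also need the following observation. Suppose that $x\in\g_a$, $y\in\g_{-a}$, $a([x,y])=0$, and $b([x,y])\neq0$ for some root $b$. Then the commutator $[x,y]$ acts by a nonzero scalar on $\bigoplus_k\g_{b+ka}$. So this space is infinite-dimensional, and hence $a(\f)=0$.

By \eqref{gen}, applied to an element of $\g_0\setminus\f$, there are a root $a$ of nonzero weight and $x\in\g_a$, $y\in\g_{-a}$ with $c=[x,y]\notin\f$. By \eqref{iso}, $a(\h_a)=0$. Extend the weight of $a$ by zero to a linear form on $\g$. It is not $\g$-invariant since $\g$ is perfect, and the $\g_b$ with $b(c)\neq0$ generate $\g$. So for one such $b$ there are $z\in\g_b$ and $w\in\g_{-b}$ such that $c'=[z,w]$ satisfies $a(c')\neq0$. The observation gives $a(\f)=0$, so $c'\notin\f$ and $b(\h_b)=0$. Applying the observation to $z,w$ gives $b(\f)=0$. By \eqref{iso}, $a+b$ vanishes on $\h_{a+b}$ and $a-b$ vanishes on $\h_{a-b}$.

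Consider $P=[[x,z],[y,w]]\in\h_{a+b}$ and $Q=[[x,w],[y,z]]\in\h_{a-b}$. The Jacobi identity writes each of them as the sum of an element of $\h_a$ and an element of $\h_b$. As $a(\h_a)=b(\h_b)=0$, we get
\begin{align*}
a(P+Q)&=a\bigl([w,[y,[x,z]]]-[w,[x,[y,z]]]\bigr)=a(c')b(c),\\
b(P-Q)&=b\bigl([x,[z,[y,w]]]-[x,[w,[y,z]]]\bigr)=a(c')b(c).
\end{align*}
Hence $0=(a+b)(P)+(a-b)(Q)=2a(c')b(c)$, a contradiction.
\end{proof}

We fix such $\alpha,x,y,c$ and identify the span of $x,c,y$ with $\s$. An element of a right $R$-module is called {\em $(A,D)$-finite} if it is killed by a nonzero polynomial in $A$ of degree at most $D$, and similarly for the other generators.

\begin{lemma}\label{channels}
For every $D$ there is $D'$ with the following properties. Let $H$ be a right $R$-module that is killed, for each $i$, by a nonzero polynomial in $\Omega_i$ of degree at most $D$. Let $f,f'\in H$.
\begin{enumerate}[(a)]
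\item If $f$ is $(A,D)$-finite and $(B,D)$-finite, then $\dim fR\leq D'$. The same holds for any other two of $A,B,C$.
\item If $f$ is $(B,D)$-finite, $f'$ is $(C,D)$-finite and $f-f'$ is $(A,D)$-finite, then $f$ is $(A,D')$-finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $D$. If $f$ is $B$-finite of bounded degree, then $Y=fZ[B]$ has bounded dimension. By \eqref{R2}, the space $Y+YA+YAB$ is stable under $B$. So $fA$ is again $B$-finite of bounded degree, and so are $fB$ and the $f\Omega_i$.

In (a), it follows that $fZ[A]+fZ[A][A,B]$ is spanned by a bounded number of vectors, each $B$-finite of bounded degree. Now apply \eqref{R3}.

In (b), let $p(A)$ kill $f-f'$. The vector $fp(A)=f'p(A)$ is both $B$-finite and $C$-finite of bounded degree. By (a) it generates a module of bounded dimension, so it is killed by a polynomial in $A$ of bounded degree.
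\end{proof}

\begin{lemma}\label{eigen}
For every $D$ there is $D'$ with the following property. Given $\omega_3,\omega_4,\theta\in\C$, there are at most $D'$ numbers $\omega$ for which $R$ has a simple module of dimension at most $D$ on which $\Omega_1,\Omega_2,\Omega_3,\Omega_4$ act as $\omega,\omega,\omega_3,\omega_4$ and $B$ has the eigenvalue $\theta$.
\end{lemma}

\begin{proof}
Consider the set of all $(\omega,\omega_3,\omega_4,\theta)$ for which there is an irreducible pair of matrices $A,B$ of some size $k\leq D$, satisfying \eqref{R1} and \eqref{R2}, with $\theta$ an eigenvalue of $B$. This set is constructible. It is therefore enough to show that $|\omega|$ is bounded when $\omega_3,\omega_4,\theta$ are fixed: the fibres are then finite, and the finite fibres of a constructible set have bounded cardinality.

By \eqref{R2}, $A$ can connect the generalized eigenspaces of $B$ with eigenvalues $\theta_1\neq\theta_2$ only if $(\theta_1-\theta_2)^2=2(\theta_1+\theta_2)$. For $\theta_1=\nu^2-\frac14$ this means $\theta_2=(\nu\pm1)^2-\frac14$. By irreducibility, all eigenvalues of $B$ have the form $(\nu+j)^2-\frac14$, with one $\nu$ and integers $|j|<D$. The same holds for $A$, with another $\nu$.

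Let $\omega\to\infty$. The eigenvalues of $B$ stay bounded, and $\delta=2\omega+O(1)$. Subtracting the traces of \eqref{R1} and \eqref{R2} gives
\begin{equation}\label{trace}
\tr(A^2-\delta A)=k\omega^2+O(|\omega|).
\end{equation}
If $A$ is singular, its eigenvalues are bounded, and the left side is $O(|\omega|)$. Otherwise, multiply \eqref{R1} by $A^{-1}$ and take the trace. This gives $\tr A=k\delta-2\tr B$, so the mean eigenvalue of $A$ is $\delta+O(1)$. By their form, all eigenvalues of $A$ are then $\delta+O(|\omega|^{1/2})$, and the left side of \eqref{trace} is $O(|\omega|^{3/2})$. Both cases are impossible for large $|\omega|$.
\end{proof}

A {\em string} is an $\s$-submodule of $\g$ of the form $M=\bigoplus_k\g_{\beta+k\alpha}$. Its $c$-weights lie in one coset of $2\Z$ and have multiplicity at most $N$. A simple subquotient of $M$ has weights unbounded above, or has weights unbounded below, or is finite-dimensional and contains the weight $0$ or $1$. Each kind occurs at most $N$ times. So $M$ is killed by a nonzero polynomial $p_M(\Omega)$ of degree at most $3N$.

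Let $M,M_1,\dots,M_k$ be strings. The operators $(\ad z_1\cdots\ad z_k)|_M$, $z_i\in M_i$, span an $\s$-submodule of $\Hom(M,\g)$. We call it a {\em block of length $k$ on $M$}.

\begin{lemma}\label{blocks}
There is $D_k$, depending only on $k$ and $N$, such that every block of length at most $k$ is killed by a nonzero polynomial in $\Omega$ of degree at most $D_k$.
\end{lemma}

\begin{proof}
A block of length $0$ is trivial, and a block of length $1$ is a quotient of a string. Let $k\geq2$. Let $M'$ be the string containing $[M_1,M]$, and $M''$ the string into which the block maps $M$. Let $X$ be the span of the restrictions of the operators $\ad z_2\cdots\ad z_k$ to $M+M'$. It embeds into the direct sum of two blocks of length $k-1$.

The algebra $R$ acts from the right on $H=\Hom_\s(M_1\otimes X\otimes M,M'')$. Each $\Omega_i$ satisfies a polynomial of degree at most $\max(3N,2D_{k-1})$ on $H$. Define $f,f'\in H$ by
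\[
f(z\otimes q\otimes v)=[z,qv],\qquad f'(z\otimes q\otimes v)=q[z,v].
\]
The vectors $qv$ lie in a single string, so $f$ is $(B,3N)$-finite. Likewise $f'$ is $(C,3N)$-finite. The operators $[\ad z,q]|_M$ lie in a sum of $k-1$ blocks of length $k-1$, so $f-f'$ is $(A,(k-1)D_{k-1})$-finite. By Lemma~\ref{channels}(b), $f$ is $A$-finite of bounded degree, which is the claim.
\end{proof}

\subsection{The key lemma}

\begin{lemma}\label{key}
No power of $x$ belongs to $J(\g)$.
\end{lemma}

\begin{proof}
Assume the contrary, say $x^k\equiv a$ modulo $I(\g)$ with $a\in U_{k-1}(\g)$. We first show that, for some $m$,
\begin{equation}\label{nilp}
x^d\in U_m(\g)+I(\g)\quad\text{for all }d.
\end{equation}
By \eqref{gen}, we can choose root vectors $z_1,\dots,z_n$ of nonzero $c$-weight, including $x$ and $y$, that generate a subalgebra $\g'$ with $a\in U(\g')$. This subalgebra is perfect, so $\g'=\sum_i[\g',z_i]$. Let $J'=\operatorname{gr}(I(\g)\cap U(\g'))\subset S(\g')$. The radical of $J'$ contains $x$ and is stable under $\ad\g'$, so it contains $c$ and all $z_i$. After increasing $k$ we have $z_i^k\in J'$ for all $i$.

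For $w\in\g'$, applying $(\ad w)^k$ to $z_i^k$ gives $[w,z_i]^k\in J'+(z_i)$. Hence $[w,z_i]^{k^2}\in J'$, and so $v^{nk^2}\in J'$ for every $v\in\g'$. By polarization $S^{nk^2}(\g')\subset J'$. This proves \eqref{nilp} with $m=nk^2-1$.

Now fix a string $M$ and an integer $d$ with $(\ad x)^{2d}M\neq0$. Under the adjoint action, $x^d$ is an eigenvector of $\Omega$ with eigenvalue $\omega=d(d+1)$. By \eqref{nilp}, $(\ad x)^d|_M$ lies in a finite sum of blocks of length at most $m$, each consisting of endomorphisms of $M$. By Lemma~\ref{blocks}, it lies in the sum of the generalized $\omega$-eigenspaces of $\Omega$ in these blocks. Its square is nonzero. So two of these eigenspaces $X_1,X_2$, possibly equal, give a nonzero element
\[
f\in\Hom_\s(X_1\otimes X_2\otimes M,M),\qquad f(q_1\otimes q_2\otimes v)=q_1q_2v.
\]
The product $X_1X_2$ lies in a block of length at most $2m$, so $f$ is $(A,D_{2m})$-finite. Also $f$ is killed by $p_M(B)$. By Lemma~\ref{channels}(a), $\dim fR$ is bounded in terms of $m$ and $N$.

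Some simple subquotient of $fR$ is as in Lemma~\ref{eigen}, with $\omega_3,\omega_4,\theta$ among the roots of $p_M$. So the number of possible $d$ is bounded independently of $M$. Thus $\ad x$ is nilpotent on $\g$, say $(\ad x)^j=0$. Every simple $\s$-subquotient of $\g$ then has dimension at most $j$, and $c$ has finitely many eigenvalues. This contradicts Lemma~\ref{triple}.
\end{proof}

Let $P$ be a minimal prime over $J(\g)$ with $x\notin P$. The root vectors in $P$ span a proper graded ideal, so $P$ contains no nonzero root vector. Invert one nonzero vector from each root space in $S(\g)/P$ and apply the Nullstellensatz. We conclude:
\begin{equation}\label{point}
\text{$J(\g)$ has a zero in $\g^*$ that vanishes on no root space.}
\end{equation}

\subsection{Realization by vector fields}

If $\kk$ is a $\Lambda$-graded Lie algebra, then $d\in\Hom(\Lambda,\C)$ acts on it as the derivation equal to $d(\gamma)$ on $\kk_\gamma$. For $\xi\in\kk^*$ put
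\[
K_\xi=\{z\in\kk:\xi(dz)=0\text{ for all }d\},\qquad \kk^\xi=\{z\in\kk:\xi([z,\kk])=0\}.
\]
If $\xi$ vanishes on no root space, then $\kk/K_\xi\cong\Lambda\otimes\C$. The linear forms vanishing on $K_\xi$ are then exactly the forms $\xi\circ d$, and $d\mapsto\xi\circ d$ is injective.

\begin{lemma}\label{isotropy}
Let $\kk$ be balanced and uniformly bounded, and let $\xi$ be a zero of $J(\kk)$ that vanishes on no root space. Then $K_\xi$ is spanned by sums $z_1+\dots+z_n$ of root vectors with $\xi(z_i)=1$ whose degrees add up to $0$. Moreover, $\xi([K_\xi,K_\xi])=0$.
\end{lemma}

\begin{proof}
Choose a basis of root vectors on which $\xi=1$. Then $K_\xi$ is the space of linear relations among their degrees in $\Lambda\otimes\C$. As $\kk$ is balanced, any finite set of basis vectors occurs in a relation with positive integer coefficients that holds in $\Lambda$. So such relations span, which proves the first claim.

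Let $z=\sum z_i$ and $w=\sum w_i$ be two such sums, and put $a=\prod z_i$, $b=\prod w_i$ in $U(\kk)$. Their symbols satisfy $\bar a(\xi)=\bar b(\xi)=1$ and $\{\bar a,\bar b\}(\xi)=\xi([z,w])$. Both $a$ and $b$ preserve each $\kk_\beta$. If $\dim\kk_\beta\leq N$, then $1,a,\dots,a^N$ are linearly dependent on $\kk_\beta$. So for every $j\geq1$,
\[
\sum_{\pi}\operatorname{sgn}(\pi)\,a^{\pi(0)}b^ja^{\pi(1)}b^j\cdots b^ja^{\pi(N)}\in I(\kk),
\]
where $\pi$ runs over the permutations of $\{0,\dots,N\}$. By the Vandermonde formula, this element is, up to sign, the image under multiplication of
\[
\prod_{0\leq i<l\leq N}(\Delta_{i+1}+\dots+\Delta_l)\,(b^j\otimes\dots\otimes b^j),
\]
where $\Delta_i$ is $\ad a$ in the $i$-th of the $N$ factors. Replacing $b$ by $\bar b$ and $\ad a$ by $\{\bar a,\cdot\}$ therefore gives an element of $J(\kk)$. Its value at $\xi$ is a polynomial in $j$. With $s=N(N+1)/2$, the coefficient of $j^s$ is $\xi([z,w])^s\prod_{i<l}(l-i)$. This polynomial vanishes identically, so $\xi([z,w])=0$.
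\end{proof}

\begin{lemma}\label{real}
Let $\kk$ be a perfect graded Lie algebra of countable dimension with a proper subalgebra of finite codimension. Then there is a nonzero homomorphism $\rho:\kk\to\mathcal W_m$ whose image is finite-dimensional or dense in a Cartan algebra, and such that each nonzero $\rho(\kk_\gamma)$ contains a field not vanishing at the origin.
\end{lemma}

\begin{proof}
Let $m$ be the least codimension of a proper subalgebra, and take a realization given by (C1). Consider all derivatives of the coefficients of the fields in its image. Adjoin the inverse of one nonzero coefficient from each root space with nonzero image, and the inverse of the determinant of $m$ fields that are independent at the origin. These generate a differential algebra $\mathcal O$ of countable dimension.

Choose a homomorphism $\varphi:\mathcal O\to\C$. The Taylor map $g\mapsto\sum_\nu\varphi(\partial^\nu g)\tau^\nu/\nu!$ is a homomorphism of differential algebras $\mathcal O\to\C[[\tau]]$. It gives a new realization $\rho$ with the required property on root spaces. The stabilizer of the origin still has codimension $m$, so it is maximal, and (C2) applies.
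\end{proof}

In the next two lemmata $\kk$ is perfect, balanced and uniformly bounded, and contains a homogeneous $\mathfrak{sl}_2$-triple $x,c,y$ with $c\in\kk_0$. We are given $\rho:\kk\to\mathcal W_m$ with dense image in a Cartan algebra $\LL$. We assume that $\rho$ is injective on each root space, and that the image of each root space contains a field not vanishing at the origin.

\begin{lemma}\label{embed}
There are an $m$-dimensional subspace $\dd\subset\Hom(\Lambda,\C)$ and formal coordinates $\tau\in\dd$ such that every $z\in\kk_\gamma$ has $\rho(z)=e^{\gamma(\tau)}u$ with $u\in\dd$. The map $z\mapsto t^\gamma u$ embeds $\kk$ into $\C[\Lambda]\otimes\dd$. Moreover, either $\LL=\mathcal W_m$ (type $W$), or $m\geq2$ and $\LL$ consists of the fields preserving $e^{\chi(\tau)}d\tau$ for some $0\neq\chi\in\dd^*$ (type $S$).
\end{lemma}

\begin{proof}
Let $\kk_{(j)}$ be the preimage of the fields vanishing to order at least $j$. Choose $p$ as in (C4) and outside countably many proper subspaces, so that $\xi(z)=p(\rho(z)(0))$ vanishes on no root space. Up to sign, $\xi([z,w])$ is the value of the canonical symplectic form on the lifts of $\rho(z),\rho(w)$ at $(0,p)$. So (C4) gives $\dim\kk/\kk^\xi=2m$ and $\kk_{(2)}\subset\kk^\xi\subset\kk_{(1)}$.

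An element $a\in U_j(\kk)\cap I(\kk)$ kills $\LL$ by continuity. It acts on vector fields as a differential operator of order at most $j$ with scalar principal symbol. Apply it to the field in (C4) and evaluate at the origin. This gives $\bar a(\xi)v=0$, where $\bar a\in S^j(\kk)$ is the symbol. So $\xi$ is a zero of $J(\kk)$.

Let $\dd$ consist of those $d\in\Hom(\Lambda,\C)$ for which $\xi\circ d$ vanishes on some $\kk_{(j)}$, $j\geq2$. By Lemma~\ref{isotropy}, the image of $K_\xi$ in the symplectic space $\kk/\kk^\xi$ is isotropic. So the forms vanishing on $K_\xi+\kk^\xi$ make up a space of dimension at least $m$. Hence $\dim\dd\geq m$.

Let $d\in\dd$, with $j$ as above. For $w\in\kk_{(j+1)}$ and $z\in\kk$ we have
\[
\xi([dw,z])=\xi(d[w,z])-\xi([w,dz])=0.
\]
Thus $d\kk_{(j+1)}\subset\kk^\xi\subset\kk_{(1)}$. Since $\kk_{(i+1)}=\{w\in\kk_{(i)}:[w,\kk]\subset\kk_{(i)}\}$ for $i\geq1$, induction gives $d\kk_{(j+i)}\subset\kk_{(i)}$. So $d$ induces a continuous derivation of $\LL$. By (C3) this derivation is given by a field $\hat d$, and the fields $\hat d$ commute.

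Suppose that $d\neq0$ and $\hat d(0)=0$. Then $d$ acts on $\kk/\kk_{(1)}$, and for every root $\gamma$ the number $d(\gamma)$ is an eigenvalue there. So $d$ has finitely many eigenvalues on $\kk$. Take $z\in\kk_\gamma$ with $d(\gamma)\neq0$ and $\xi(z)\neq0$. Then $\ad z$ is nilpotent, so a power of $z$ lies in $J(\kk)$. This contradicts $\xi(z)\neq0$.

Hence $d\mapsto\hat d(0)$ is injective and $\dim\dd=m$. In suitable coordinates $\tau\in\dd$, the fields $\hat d$ are the constant fields. The equations $[\hat d,\rho(z)]=d(\gamma)\rho(z)$ give $\rho(z)=e^{\gamma(\tau)}u$. Such fields have the bracket \eqref{br}, so we obtain the embedding.

Finally we use the second part of (C3). A translation invariant hyperplane field is integrable, which excludes $\mathcal K_m$. For $\mathcal S_m$ and $\mathcal H_m$ the defining form is $e^{\chi(\tau)}$ times a constant form. For $\mathcal H_m$, where $m\geq4$, closedness forces $\chi=0$. If $\chi=0$, then $\LL$ preserves $d\tau$. But for $x=t^\alpha u$ and $y=t^{-\alpha}v$, the relation $[[x,y],x]=2x$ reads $u(\alpha)v(\alpha)=-1$. So $\rho(x)$ has nonzero divergence with respect to $d\tau$, and $\chi=0$ is impossible.
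\end{proof}

Write $V=\dd^*$ and $\kk_\beta=t^\beta\dd_\beta$. In type $W$ put $r=m$. In type $S$ put $r=m-1$; here $\dd_\beta\subset\ker(\beta+\chi)$. In type $S$ we also have $\dd_\beta=0$ if $\beta=-\chi$ in $V$, because $\kk$ is perfect and all brackets of this degree vanish by \eqref{br}. So $\dim\dd_\beta\leq r$ in all cases. Put
\[
\Phi=\{\beta\in\Lambda:\dim\dd_\beta=r\}.
\]
By \eqref{br}, the element $t^\gamma u$ acts from $t^\beta\dd$ to $t^{\beta+\gamma}\dd$ by the matrix
\begin{equation}\label{mat}
u(\beta)-u\otimes\gamma,\qquad\text{with determinant }u(\beta)^{m-1}\bigl(u(\beta)-u(\gamma)\bigr).
\end{equation}
Here $u\otimes\gamma$ is the map $v\mapsto v(\gamma)u$, which is the Jacobian of $e^{\gamma(\tau)}u$ at the origin.

\begin{lemma}\label{full}
The image of $\Phi$ in $V$ is Zariski dense. In particular, $m\leq N+1$ if $\dim\kk_\beta\leq N$ for all $\beta$.
\end{lemma}

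\begin{proof}
First let $r\geq2$. By \eqref{mat}, the elements of degree $0$ in $U(\kk)$ act on $t^\beta\dd$ by matrices that are polynomial in $\beta\in V$. Let $\mathcal A$ be the $\C(V)$-algebra generated by these matrices. We claim that $\dim\mathcal A\geq m^2-m+1$.

Keep $p$ and $\xi$ from the previous proof, and substitute $\beta=sp$. The resulting matrices generate a $\C(s)$-algebra of dimension at most $\dim\mathcal A$. The values at $s=\infty$ of its elements regular there form an algebra $\mathcal A_\infty\subset\End\dd$ of the same dimension. Let $z=z_1+\dots+z_n$ be as in Lemma~\ref{isotropy}, with $z_i=t^{\gamma_i}u_i$ and $u_i(p)=1$. Then $z_1\cdots z_n$ acts by
\[
s^n+s^{n-1}\Bigl(\text{a scalar}-\sum_iu_i\otimes\gamma_i\Bigr)+O(s^{n-2}).
\]
So $\mathcal A_\infty$ contains the Jacobian at the origin of every element of $K_\xi$.

Let $T\in\End\dd$ satisfy $p\circ T=0$, and also $\tr T=0$ in type $S$. By density, some $z\in\kk_{(1)}$ has Jacobian $T$. For $d\in\dd$ we have $\xi(dz)=p(Td)=0$. Every linear form vanishing on $K_\xi+\kk_{(2)}$ equals $\xi\circ d$ with $d\in\dd$. Hence $z\in K_\xi+\kk_{(2)}$, and so $T\in\mathcal A_\infty$. As $r\geq2$, these $T$ and the identity generate the whole stabilizer of $\ker p$. The claim follows.

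The stabilizer of a $j$-dimensional subspace has dimension $m^2-j(m-j)$. By Burnside's theorem over the algebraic closure of $\C(V)$, the algebra $\mathcal A$ is therefore either the full matrix algebra or the full stabilizer of a nontrivial subspace $Y$. In the second case $Y$ is the only nontrivial invariant subspace, so it is defined over $\C(V)$. In type $S$ the second case holds, with $Y(\beta)=\ker(\beta+\chi)$. Hence, for $\beta$ outside a hypersurface, the invariant subspace $\dd_\beta$ is $0$, $Y(\beta)$ or $\dd$.

Now allow any $r\geq1$, and suppose that $\Phi$ is not dense. Then, outside a hypersurface, either $\dd_\beta=0$ for all $\beta$, or we are in type $W$ and $\dd_\beta\subset Y(\beta)$ for all $\beta$. Clearing denominators and multiplying by an equation of the hypersurface, we get a polynomial map $P:V\to V$ with $P(\beta)(\dd_\beta)=0$ for all $\beta\in\Lambda$. It can be chosen so that $P(\beta)(v)\neq0$ for some field $e^{\beta(\tau)}v\in\LL$ with $\beta\in V$. The constant coefficient differential operator $P(\partial)$ then kills $\rho(\kk)$ but not its closure, which is absurd.
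\end{proof}

We return to $\g$. When $\Lambda$ has finite rank, the next lemma is immediate from \eqref{point} and Lemma~\ref{isotropy}. In general we need the uniform bound of Lemma~\ref{full}.

\begin{lemma}\label{codim}
The algebra $\g$ has a proper subalgebra of finite codimension.
\end{lemma}

\begin{proof}
Let $\Lambda'\ni\alpha$ be a finitely generated subgroup. Let $\g'$ be generated by the $\g_\gamma$ with $\gamma\in\Lambda'$ and $\gamma(c)\neq0$. By \eqref{gen}, these subalgebras exhaust $\g$. Each of them is perfect and is generated by $c$ as an ideal. Fix a nonzero root vector $z\in\g_b$ with $b(c)\notin\{0,\pm1,\dots,\pm4\}$. Take $\Lambda'$ so large that $z\in\g'$ and $c$ lies in the ideal of $\g'$ generated by $z$.

{\em Step 1: $\g'$ has no nonzero finite-dimensional quotient.} Otherwise it has a finite-dimensional simple quotient $\mathfrak l$. Let $\kappa$ be the pull-back of the Killing form of $\mathfrak l$, so that $\kappa(c,c)>0$. The degree zero part of $\kappa$ is an invariant form. Its radical is a graded ideal not containing $c$, hence not containing $z$. So $\kappa(z,w)\neq0$ for some $w\in\g'_{-b}$. The element $c'=[z,w]$ satisfies $\kappa(c',h)=b(h)\kappa(z,w)$ for $h\in\g'_0$, so it is nonzero in $\mathfrak l$. If $b(c')=0$, then $c'$ acts on $\mathfrak l$ both semisimply and, by Lie's theorem, nilpotently, which is impossible. So we may assume that $b(c')=2$.

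Now $c$ and $c'$ both have integer eigenvalues on $\mathfrak l$, and
\[
b(c)=\frac{2\kappa(c,c')}{\kappa(c',c')},\qquad \alpha(c')=\frac{2\kappa(c,c')}{\kappa(c,c)}
\]
are nonzero integers. By the Cauchy--Schwarz inequality their product is at most $4$. This contradicts the choice of $b$.

{\em Step 2: there is $\eta\in(\g')^*$ with $\eta(c)=1$ such that $\eta([\cdot,\cdot])$ has rank at most $2N+2$.} Let $\xi$ be as in \eqref{point}. The subspace $K_\xi\cap\g'$ has finite codimension in $\g'$ and is isotropic by Lemma~\ref{isotropy}. So the stabilizer of $\xi|_{\g'}$ is a proper subalgebra of finite codimension.

Among the graded quotients of $\g'$ that have such a subalgebra, choose one, $\kk$, whose roots generate a group of least rank. Take $\rho$ from Lemma~\ref{real}. After dividing $\kk$ by the graded ideal $\bigoplus_\gamma\ker\rho|_{\kk_\gamma}$, we may assume that $\rho$ is injective on root spaces. Note that $\rho(c)\neq0$.

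If $\kk$ were not balanced, then $\bigoplus_{\gamma\in M^\times}\kk_\gamma$ from Subsection~\ref{s2.1} would be a quotient of smaller rank. It is also a subalgebra containing $c$. Its elements whose images vanish to a sufficiently high order would form a proper subalgebra of finite codimension, contrary to the choice of $\kk$. So $\kk$ is balanced.

By Step~1, $\rho(\kk)$ is dense in a Cartan algebra. By Lemmata~\ref{embed} and~\ref{full}, $\rho(c)$ is a nonzero constant field and $m\leq N+1$. Take $\eta(w)=p(\rho(w)(0))$, where $p(\rho(c))=1$. The rank of $\eta([\cdot,\cdot])$ is at most $2m$.

{\em Step 3.} The two conditions of Step~2, imposed on $\eta\in\g^*$, form a system of polynomial equations in countably many variables. Every finite subsystem has a solution by Step~2. By the Nullstellensatz the whole system has a solution $\eta$. Then $\g^\eta$ is a proper subalgebra of finite codimension.
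\end{proof}

\subsection{The support}\label{s3.5}

Apply Lemma~\ref{real} to $\g$. By graded simplicity, $\rho$ is injective on root spaces. Hence $c$ has infinitely many eigenvalues on $\rho(\g)$, which is therefore infinite-dimensional. So Lemmata~\ref{embed} and~\ref{full} apply, and we regard $\g$ as a subalgebra of $\C[\Lambda]\otimes\dd$. By \eqref{mat},
\begin{equation}\label{move}
\beta\in\Phi,\quad t^\gamma u\in\g,\quad u(\beta)\notin\{0,u(\gamma)\}\quad\Longrightarrow\quad\beta+\gamma\in\Phi.
\end{equation}
For a finite set $F\subset\Lambda$ put $\Phi_F=\{\beta:\beta+F\subset\Phi\}$. Since $\g$ is balanced, \eqref{move} shows that $\Phi_F$ contains all points of $\Phi$ outside finitely many affine hyperplanes of $V$. So $\Phi_F$ is Zariski dense.

Suppose that $\gamma\in\Lambda$ maps to $0$ in $V$. Then $\{z\in\g:t^\gamma z\in\g\}$ is a graded ideal. It contains $\g_\beta$ for $\beta\in\Phi_{\{0,\gamma\}}$, so it equals $\g$. Thus $\dd_\beta$ depends only on the image of $\beta$ in $V$. In other words, $\g$ is the pull-back of an algebra graded by the image of $\Lambda$. So we may, and now do, assume that $\Lambda\subset V$.

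Put $E=\varnothing$ in type $W$ and $E=\{-\chi,-2\chi\}\cap\Lambda$ in type $S$. Choose a basis $e_1,\dots,e_m\in\Lambda$ of $V$, and set
\[
F=\Bigl\{\sum n_ie_i:n_i\in\Z,\ |n_i|\leq6\Bigr\},\qquad\Phi^\circ=\{\beta\in\Lambda:\beta+F\subset\Phi\cup E\}.
\]

\begin{lemma}\label{semi}
The set $\Phi^\circ$ is closed under addition.
\end{lemma}

\begin{proof}
Let $\beta,\beta'\in\Phi^\circ$ and $f\in F$ be such that $\zeta=\beta+\beta'+f\notin E$. We must show that $\zeta\in\Phi$. Let $\gamma$ range over $\beta+(F\cap(f-F))$. This is a grid with at least seven points in each direction, and both $\gamma$ and $\zeta-\gamma$ lie in $\Phi\cup E$. By \eqref{move}, it suffices to find $\gamma$ with $\gamma,\zeta-\gamma\notin E$ and $u\in\dd_\gamma$ such that $u(\zeta-\gamma)\neq0$ and $u(\zeta-2\gamma)\neq0$.

In type $W$ this excludes only $\gamma=\zeta$ and $2\gamma=\zeta$. In type $S$ the two values of $u$ equal $u(\zeta+\chi)$ and $u(\zeta+2\chi)$. So we exclude at most four points and the two lines $\gamma+\chi\in\C(\zeta+\chi)$ and $\gamma+\chi\in\C(\zeta+2\chi)$. In both types the excluded set lies in six affine hyperplanes, and these cannot cover the grid.
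\end{proof}

Fix $\beta_0$ such that $\beta_0,\beta_0+e_1,\dots,\beta_0+e_m\in\Phi^\circ$. Call a subgroup $\Lambda'\subset\Lambda$ {\em large} if it contains $\beta_0$ and the $e_i$ and is generated as a monoid by finitely many roots. Since $\g$ is balanced, every finite subset of $\Lambda$ lies in a large subgroup.

\begin{lemma}\label{support}
Let $\Lambda'$ be large. There are $\ell_1,\dots,\ell_k\in\dd$, integer valued on $\Lambda'$, and $\varepsilon_1,\dots,\varepsilon_k\in\Lambda'$ with the following properties.
\begin{enumerate}[(a)]
\item $\ell_i(\varepsilon_j)=\delta_{ij}$ and $t^{-\varepsilon_i}\ell_i\in\g$. In type $S$, $\ell_i(\chi)=1$.
\item If $\gamma\in\Lambda'$ is a root and $\ell_i(\gamma)<0$, then $\g_\gamma$ is spanned by an element of the form \eqref{dem}.
\item If $\gamma\in\Lambda'\setminus E$ and $\ell_i(\gamma)\geq0$ for all $i$, then $\gamma\in\Phi$.
\end{enumerate}
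\end{lemma}

\begin{proof}
In this proof all roots and all subsets of $\Lambda$ are taken inside $\Lambda'$. By Lemma~\ref{semi}, $\Phi^\circ$ is still Zariski dense. Hence so are $\Phi$ and, by \eqref{move}, all $\Phi_{F'}$ with $F'\subset\Lambda'$ finite. In particular, both $\Phi$ and $\Phi^\circ$ generate $\Lambda'$ as a group. Let $\sigma$ be the set of $\lambda\in\Hom(\Lambda',\mathbb R)$ that are nonnegative on $\Phi^\circ$. It is a closed convex cone containing no line.

{\em Step 1: $\lambda\in\sigma$ if and only if $\lambda$ is bounded below on $\Phi$.} If $\lambda$ is bounded below on $\Phi$, it is bounded below on the semigroup $\Phi^\circ$, so $\lambda\in\sigma$. Conversely, choose a finite set $\Psi\subset\Phi_F$ on which no nonzero polynomial of degree at most $2|F|$ vanishes identically. For $\beta\in\Phi$ and $0\neq u\in\dd_\beta$, some $\psi\in\Psi$ has $u(\psi+f)\notin\{0,u(\beta)\}$ for all $f\in F$. By \eqref{move}, $\psi+\beta\in\Phi^\circ$. So every $\lambda\in\sigma$ is bounded below on $\Phi$.

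{\em Step 2: exceptional roots.} Call a root $\gamma$ {\em exceptional} if some element of $\sigma$ is negative on it. Let $\gamma$ be exceptional and $0\neq u\in\dd_\gamma$. By Step~1, no ray $\beta+\Z_{\geq0}\gamma$ lies in $\Phi$. So by \eqref{move}, for each $\beta\in\Phi$ there is $j\geq0$ with $u(\beta+j\gamma)\in\{0,u(\gamma)\}$. As $\Phi$ is dense, $u(\gamma)\neq0$. This holds for all nonzero $u\in\dd_\gamma$, so $\dd_\gamma=\C\ell_\gamma$ for a unique $\ell_\gamma$ with $\ell_\gamma(\gamma)=-1$. Moreover, $\ell_\gamma(\Phi)\subset\Z_{\geq-1}$. Hence $\ell_\gamma$ is integer valued on $\Lambda'$ and lies in $\sigma$.

If $\beta\in\Phi$ and $\ell_\gamma(\beta)\geq0$, then \eqref{move} gives $\beta+\ell_\gamma(\beta)\gamma\in\Phi$. So, by Step~1, the linear map
\[
\pi_\gamma:\lambda\mapsto\lambda+\lambda(\gamma)\ell_\gamma
\]
sends $\sigma$ into itself. Its kernel is $\mathbb R\ell_\gamma$.

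Let $\gamma'$ be a root with $\ell_\gamma(\gamma')<0$. Then $\gamma'$ is exceptional, and $\ell_\gamma=|\ell_\gamma(\gamma')|\,\ell_{\gamma'}+\pi_{\gamma'}(\ell_\gamma)$. Apply $\pi_\gamma$. Since $\sigma$ contains no line, we get $\pi_\gamma(\ell_{\gamma'})=0$. Both $\ell_\gamma$ and $\ell_{\gamma'}$ map $\Lambda'$ onto $\Z$ and lie in $\sigma$, so $\ell_{\gamma'}=\ell_\gamma$.

Every nonzero $\lambda\in\sigma$ is negative on one of the finitely many roots that generate $\Lambda'$ as a monoid. So there are only finitely many distinct $\ell_\gamma$; call them $\ell_1,\dots,\ell_k$. They satisfy (b). If $\lambda$ spans an extreme ray of $\sigma$ and $\lambda(\gamma)<0$ for a root $\gamma$, then $\lambda=|\lambda(\gamma)|\,\ell_\gamma+\pi_\gamma(\lambda)$ shows that $\lambda\in\mathbb R\ell_\gamma$. Therefore $\ell_1,\dots,\ell_k$ generate $\sigma$.

{\em Step 3: proof of (a).} Let $I$ be the set of indices $i$ for which there is a root $-\varepsilon_i$ with $\ell_j(\varepsilon_i)=\delta_{ij}$ for all $j$. Suppose that some index is not in $I$. Then $\sum_{i\notin I}\ell_i$ is nonzero, so it is negative on some root $\gamma$. By (b), $\ell_i(\gamma)=-1$ for one $i\notin I$, $\ell_j(\gamma)=0$ for the other $j\notin I$, and $\ell_j(\gamma)\geq0$ for $j\in I$. For $j\in I$ we have
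\[
[t^{-\varepsilon_j}\ell_j,t^\gamma\ell_i]=\ell_j(\gamma)\,t^{\gamma-\varepsilon_j}\ell_i.
\]
Using these brackets we can arrange that $\ell_j(\gamma)=0$ for all $j\in I$. Then $i\in I$, a contradiction. So all $\varepsilon_i$ exist. In type $S$, $t^{-\varepsilon_i}\ell_i\in\g$ gives $\ell_i(\chi-\varepsilon_i)=0$.

{\em Step 4: proof of (c).} The image of $\Phi^\circ$ in the lattice $\Lambda'/\sum\Z\varepsilon_i$ is a semigroup that generates the lattice as a group. No nonzero real linear form is nonnegative on it, because only $0\in\sigma$ vanishes on all $\varepsilon_i$. So this image is the whole lattice. For $k=0$ this proves (c).

Let $k>0$. The $\ell_i$ are nonnegative on $\Phi^\circ$, and none vanishes identically on it. So $\Phi^\circ$ contains an element of $\sum\Z\varepsilon_i$ on which all $\ell_i$ are positive. Hence, for $\gamma$ as in (c), there is $\beta\in\Phi^\circ$ with $\beta-\gamma\in\sum\Z_{\geq0}\varepsilon_i$. By (a), $\beta\notin E$, so $\beta\in\Phi$. Applying \eqref{move} repeatedly with the elements $t^{-\varepsilon_i}\ell_i$, we descend from $\beta$ to $\gamma$.
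\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We continue with the notation of Subsection~\ref{s3.5}. Let $L(\Lambda')=\{\ell_1,\dots,\ell_k\}$ be the set constructed in the proof of Lemma~\ref{support}. Let $\Lambda'\subset\Lambda''$ be large and $\ell\in L(\Lambda'')$. Then $\ell$ is nonzero on $\Lambda'$, so it is negative on some root $\gamma\in\Lambda'$. This root is exceptional for $\Lambda'$, with $\dd_\gamma=\C\ell$ and $\ell(\gamma)=-1$. Hence $L(\Lambda'')\subset L(\Lambda')$. These finite sets therefore stabilize at some $L$, and Lemma~\ref{support} holds for $\Lambda$ itself with this $L$.

Let $G=W(\Lambda,\dd,L)$ in type $W$ and $G=\widetilde S$ in type $S$. By Lemma~\ref{support}(b), $\g\subset G$. By Lemma~\ref{support}(c), $\g_\gamma=G_\gamma$ for $\gamma\in\Lambda_+\setminus E$.

Any other root of $G$ outside $\Lambda_+$ has the form $\gamma=\beta-\varepsilon_i$ with $\beta\in\Lambda_+$ and $\ell_i(\beta)=0$. In this case $L\neq\varnothing$, so $E\cap\Lambda_+=\varnothing$ and $\beta\in\Phi$. For $v\in\dd_\beta$ we have
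\[
[t^{-\varepsilon_i}\ell_i,t^\beta v]=v(\varepsilon_i)\,t^\gamma\ell_i.
\]
We can choose $v$ with $v(\varepsilon_i)\neq0$, unless we are in type $S$ and $\beta+\chi\in\C\varepsilon_i$. As $\ell_i(\beta+\chi)=1$, that exception means $\gamma=-\chi$. So $\g=G$ in type $W$. In type $S$ we get $\g_\gamma=G_\gamma$ for all $\gamma\notin E$.

It remains to finish type $S$. Let $G'$ and $G''$ be the derived algebras of $G$. As $\g$ is perfect, $\g\subset G''$. By \eqref{br}, $G'_{-\chi}=0$. The space $G''_{-2\chi}$ is spanned by the brackets $[G'_\gamma,G'_{\gamma'}]$ with $\gamma+\gamma'=-2\chi$ and $\gamma,\gamma'\neq-\chi$. If neither degree is $-2\chi$, such a bracket lies in $\g$. Otherwise it is zero, since $G_0=\ker\chi$ acts trivially on $G_{-2\chi}$. Hence $G''\subset\g$, and $\g=S(\Lambda,\dd,L,\chi)$. \qed

\section{Root space decompositions}\label{s4}

When the grading is the root space decomposition itself, the assumption on the weights only excludes finite-dimensional algebras. The classification is then complete.

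\begin{corollary}\label{cor1}
Let $\g$ be a simple Lie algebra of countable dimension with a root space decomposition $\g=\bigoplus_{\alpha\in\g_0^*}\g_\alpha$ with respect to an abelian subalgebra $\g_0$. Suppose that the dimensions of all $\g_\alpha$, including $\g_0$, are uniformly bounded, and let $\Lambda$ be the group generated by the roots. Then $\g$ is one of the following:
\begin{enumerate}[(a)]
\item a finite-dimensional simple Lie algebra;
\item $W(\Lambda,\dd,L)$, where $\g_0=\dd$ separates the points of $\Lambda$;
\item $S(\Lambda,\dd,L,\chi)$, where $\g_0=\ker\chi$ separates the points of $\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\dim\g=\infty$, there are infinitely many weights, and Theorem~\ref{main} applies.
\end{proof}

Finally, we describe the simple uniformly bounded members of the class of algebras considered in \cite{MZ}. This gives an intrinsic characterization of $W_n$.

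\begin{corollary}\label{cor2}
Let $\g=\bigoplus_{\alpha\in\Z^n}\g_\alpha$, $n\geq1$, be a simple uniformly bounded Lie algebra whose grading is the root space decomposition with respect to the abelian subalgebra $\g_0$. Suppose that $[\g_\alpha,\g_\beta]=\g_{\alpha+\beta}$ for all $\alpha\neq\beta$. Then $\g$ is isomorphic to some $W(\Z^n,\dd,\varnothing)$ or $S(\Z^n,\dd,\varnothing,\chi)$. If $\dim\g_0=n$, then $\g\cong W_n$.
\end{corollary}

\begin{proof}
If $\g_\beta=0$ for some $\beta$, then $\g_\gamma=[\g_{\gamma-\beta},\g_\beta]=0$ for all $\gamma\neq2\beta$, which is impossible for a simple algebra. So every element of $\Z^n$ is a root, and $L=\varnothing$ in Corollary~\ref{cor1}. Since $\dim\dd\leq n$, the equality $\dim\g_0=n$ forces type $W$ and $\dd=\Hom(\Z^n,\C)$.
\end{proof}

\begin{thebibliography}{9999}
\bibitem[AM]{AM} {\em N.~Andruskiewitsch, O.~Mathieu}, Noetherian enveloping algebras of simple graded Lie algebras. arXiv:2405.15235.
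\bibitem[Bi]{Bi} {\em Y.~Billig}, Towards Kac--van de Leur conjecture: locality of superconformal algebras. Adv. Math. {\bf 400} (2022), 108295.
\bibitem[BF]{BF} {\em Y.~Billig, V.~Futorny}, Classification of simple $W_n$-modules with finite-dimensional weight spaces. J. Reine Angew. Math. {\bf 720} (2016), 199--216; arXiv:1304.5458.
\bibitem[Bl]{Bl} {\em R.~Blattner}, Induced and produced representations of Lie algebras. Trans. Amer. Math. Soc. {\bf 144} (1969), 457--474.
\bibitem[CLY]{CLY} {\em H.~Chen, M.~Liu, Y.~Yang}, Finite conformal models and the Kac--van de Leur conjecture. arXiv:2611.29212.
\bibitem[De]{De} {\em M.~Demazure}, Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona. Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 3} (1970), 507--588.
\bibitem[DZ1]{DZ1} {\em D.~Djokovi\'c, K.~Zhao}, Generalized Cartan type $W$ Lie algebras in characteristic zero. J. Algebra {\bf 195} (1997), 170--210.
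\bibitem[DZ2]{DZ2} {\em D.~Djokovi\'c, K.~Zhao}, Generalized Cartan type $S$ Lie algebras in characteristic zero. J. Algebra {\bf 193} (1997), 144--179.
\bibitem[GVZ]{GVZ} {\em V.~Genest, L.~Vinet, A.~Zhedanov}, Superintegrability in two dimensions and the Racah--Wilson algebra. Lett. Math. Phys. {\bf 104} (2014), 931--952; arXiv:1307.5539.
\bibitem[Gu]{Gu} {\em V.~Guillemin}, Infinite dimensional primitive Lie algebras. J. Differential Geom. {\bf 4} (1970), 257--282.
\bibitem[GS]{GS} {\em V.~Guillemin, S.~Sternberg}, An algebraic model of transitive differential geometry. Bull. Amer. Math. Soc. {\bf 70} (1964), 16--47.
\bibitem[IM]{IM} {\em K.~Iohara, O.~Mathieu}, Classification of simple Lie algebras on a lattice. Proc. London Math. Soc. {\bf 106} (2013), 508--564; arXiv:1107.2082.
\bibitem[Kac]{Kac} {\em V.~Kac}, Simple irreducible graded Lie algebras of finite growth. Math. USSR Izv. {\bf 2} (1968), 1271--1311.
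\bibitem[Kaw]{Ka} {\em N.~Kawamoto}, Generalizations of Witt algebras over a field of characteristic zero. Hiroshima Math. J. {\bf 16} (1986), 417--426.
\bibitem[M1]{M1} {\em O.~Mathieu}, Classification des alg\`ebres de Lie gradu\'ees simples de croissance $\leq1$. Invent. Math. {\bf 86} (1986), 371--426.
\bibitem[M2]{M2} {\em O.~Mathieu}, Classification of simple graded Lie algebras of finite growth. Invent. Math. {\bf 108} (1992), 455--519.
\bibitem[MZ]{MZ} {\em V.~Mazorchuk, K.~Zhao}, Supports of weight modules over Witt algebras. Proc. Roy. Soc. Edinburgh Sect. A {\bf 141} (2011), 155--170; arXiv:0906.0947.
\bibitem[Mo]{Mo} {\em T.~Morimoto}, The derivation algebras of the classical infinite Lie algebras. J. Math. Kyoto Univ. {\bf 16} (1976), 17--24.
\bibitem[PS]{PS} {\em I.~Penkov, V.~Serganova}, On bounded generalized Harish-Chandra modules. Ann. Inst. Fourier {\bf 62} (2012), 477--496.
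\bibitem[Pe]{Pe} {\em A.~Petukhov}, Bounded reductive subalgebras of $\mathfrak{sl}_n$. Transform. Groups {\bf 16} (2011), 1173--1182.
\bibitem[Z]{Z} {\em K.~Zhao}, Generalized Cartan type $S$ Lie algebras in characteristic $0$ (II). Pacific J. Math. {\bf 192} (2000), 431--454.
\end{thebibliography}
\end{document}
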